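\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\UU}{\mathbb U}
\newcommand{\Cube}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\dU}{\mathsf d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\MPT}{\mathbf{MPT}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Lk}{Lk}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

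\title{Real-analytic realization of a complete orbit equivalence relation and some applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Banerjee and Kunde, building on work of Foreman and Weiss, proved that measure-isomorphism of real-analytic ergodic diffeomorphisms of the torus is not a Borel relation. We determine the exact complexity of this relation: every orbit equivalence relation of a Borel action of a Polish group is Borel reducible to it. The diffeomorphisms we use are entire, weakly mixing and of zero entropy. In particular, conjugacy of measure-preserving transformations is a complete orbit equivalence relation, as conjectured by Sabok. As further applications we obtain the same complexity for volume-preserving $C^\infty$ diffeomorphisms of any compact manifold of dimension at least two, and we show that every Polish group is a quotient of a closed subgroup of the unitary group.
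\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{isomorphism problem}, which goes back to von Neumann \cite{V}, asks for a method of deciding whether two ergodic measure-preserving transformations are conjugate. Complete invariants are known for some classes, such as the transformations with discrete spectrum and the Bernoulli shifts. A series of \emph{anti-classification} results explains why the general problem has no comparable solution.
\begin{itemize}
\item Hjorth \cite{H} proved that ergodic transformations cannot be classified by countable structures. Foreman and Weiss \cite{FW1} extended this to every generic class.
\item Foreman, Rudolph and Weiss \cite{FRW} proved that the isomorphic pairs of ergodic transformations form a complete analytic set, which is therefore not Borel. In unpublished work reported in \cite{FW2}, Foreman reduced isomorphism of countable graphs to this relation.
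\item Foreman and Weiss \cite{FW2} proved that the relation remains complete analytic for $C^\infty$ diffeomorphisms of the torus, the disk and the annulus. Banerjee and Kunde \cite{BK2} did the same for real-analytic diffeomorphisms of $\T^2$.
\item Kunde \cite{Ku} obtained the smooth and real-analytic results within the weakly mixing class. Gerber and Kunde proved analogous theorems for Kakutani equivalence, for $K$-diffeomorphisms and for mixing diffeomorphisms of zero entropy \cite{GK1,GK2,GK3}.
\end{itemize}

All of these are lower bounds. There is also an evident upper bound: isomorphism is the orbit relation of the Polish group of measure-preserving transformations acting on itself by conjugation. So it is at most as complicated as a \emph{complete orbit equivalence relation} (Definition \ref{def:complete}). The gap between the bounds is large. A complete analytic relation may still be classifiable by countable structures, and for diffeomorphisms Foreman and Weiss ask whether turbulence, Hjorth's obstruction to such a classification, is present \cite[Problem 1]{FW2}.

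We show that the upper bound is attained, even in the real-analytic category. Let $\Diff^\omega_\rho(\T^d,\mu)$ be the space of Lebesgue measure-preserving diffeomorphisms homotopic to the identity which, together with their inverses, extend holomorphically to a band of width $\rho$ (see Section \ref{sec:diffeos}).

\begin{maintheorem}\label{thm:analytic}
Let $d\ge2$ and $0<\rho\le\infty$. Measure-isomorphism on $\Diff^\omega_\rho(\T^d,\mu)$ is a complete orbit equivalence relation. The same is true of its restrictions to the ergodic diffeomorphisms and to the weakly mixing diffeomorphisms of zero entropy.
\end{maintheorem}

Isomorphism of countable graphs is an orbit equivalence relation and a complete analytic set \cite{FS}. Hence Theorem \ref{thm:analytic} contains the theorems of \cite{BK2} and \cite{Ku} that isomorphism of real-analytic diffeomorphisms is complete analytic. It also shows that every turbulent orbit relation reduces to isomorphism of ergodic real-analytic diffeomorphisms, so these cannot be classified by countable structures. Classifying them is exactly as hard as classifying separable $C^*$-algebras \cite{Sa} or compact metrizable spaces \cite{Zi}.

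To our knowledge the conclusion is new even without any regularity requirement. Sabok conjectured it for abstract transformations, and it was asked separately for ergodic ones; see \cite[Sections 1.3 and 4.1]{Bu}. The parallel conjecture for minimal homeomorphisms of compact spaces was recently proved in \cite{Dai}.

\begin{maintheorem}\label{thm:abstract}
Conjugacy of measure-preserving transformations of a standard non-atomic probability space is a complete orbit equivalence relation. So are its restrictions to the ergodic and to the weakly mixing transformations.
\end{maintheorem}

Thus real-analytic diffeomorphisms of $\T^2$ are exactly as hard to classify as arbitrary measure-preserving transformations. This is so although, according to the recent preprint \cite{OA}, some ergodic transformations of zero entropy have no smooth model at all. In the $C^\infty$ category we can treat every manifold.

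\begin{maintheorem}\label{thm:smooth}
Let $M$ be a compact manifold of dimension at least two, possibly with boundary, and let $\mu$ be a probability measure with smooth positive density. Then measure-isomorphism on $\Diff^\infty(M,\mu)$ is a complete orbit equivalence relation. If $M$ is connected and carries a non-trivial smooth circle action preserving $\mu$, the same is true for the weakly mixing diffeomorphisms.
\end{maintheorem}

One step of the proof has a consequence outside ergodic theory. Gao and Pestov \cite{GP} proved the next statement for abelian groups and recorded the general case as an open question.

\begin{maintheorem}\label{thm:unitary}
Every Polish group is a topological quotient of a closed subgroup of the unitary group of $\ell^2$ with the strong operator topology.
\end{maintheorem}

We do not treat Kakutani equivalence, real-analytic manifolds other than tori, or ergodic diffeomorphisms of manifolds without a circle action.

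\subsection{Statement of anti-classification results}

We use the following notions from descriptive set theory; see \cite{Gao} for background.

\begin{definition}\label{def:complete}
Let $E$ and $E'$ be equivalence relations on standard Borel spaces $X$ and $X'$. A \emph{Borel reduction} of $E$ to $E'$ is a Borel map $f:X\to X'$ such that $x\,E\,y$ if and only if $f(x)\,E'\,f(y)$. An \emph{orbit equivalence relation} is the relation of lying in the same orbit of a Borel action of a Polish group. We call $E$ a \emph{complete orbit equivalence relation} if it is Borel reducible to some orbit equivalence relation and every orbit equivalence relation is Borel reducible to it.
\end{definition}

Let $(\UU,\dU)$ be the Urysohn space and $\Iso(\UU)$ its isometry group. Let $\Cl(\UU)$ be the standard Borel space of non-empty closed subsets of $\UU$. Its Borel structure is generated by the functions $\Lambda\mapsto\dU(u,\Lambda)$, $u\in\UU$.

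\begin{fact}[Gao--Kechris \cite{GaK}]\label{fact:GK}
The orbit relation of the action of $\Iso(\UU)$ on $\Cl(\UU)$ is a complete orbit equivalence relation.
\end{fact}

We work in two settings at once. Each consists of a manifold $M$ of dimension $d\ge2$, a circle action $(R_t)_{t\in\T}$ and a Polish space $\Diff(M)$.
\begin{itemize}
\item[$(\omega)$] $M=\T^d$, the map $R_t$ adds $t$ to the first coordinate, and $\Diff(M)=\Diff^\omega_\infty(\T^d,\mu)$.
\item[$(\infty)$] $M$ is compact and connected, $(R_t)$ is an effective smooth action preserving a probability measure $\mu$ with smooth positive density, and $\Diff(M)=\Diff^\infty(M,\mu)$.
\end{itemize}
Theorems \ref{thm:analytic}, \ref{thm:abstract} and \ref{thm:smooth} will follow from the next statement, which is proved in Section \ref{sec:proof}.

\begin{maintheorem}\label{thm:main}
In both settings there is a Borel map $\mathsf F:\Cl(\UU)\to\Diff(M)$ such that:
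\begin{enumerate}
\item every $\mathsf F(\Lambda)$ is weakly mixing and rigid, hence of zero entropy;
\item $\mathsf F(\Lambda)\cong\mathsf F(\Lambda')$ if and only if $\Lambda'=g\Lambda$ for some $g\in\Iso(\UU)$;
\item there is $\alpha\in\T$ such that every $\mathsf F(\Lambda)$ has the same infinite jet as $R_\alpha$ along $\partial M$.
\end{enumerate}
\end{maintheorem}

\subsection{Outline of the paper}

The map $\mathsf F$ is a composition
\[
\text{closed subsets of }\UU\ \longrightarrow\ \text{weighted graphs}\ \longrightarrow\ \Z^2\text{-actions}\ \longrightarrow\ \text{diffeomorphisms},
\]
and we construct the arrows from right to left.

Sections \ref{sec:approx} and \ref{sec:abc} use the approximation by conjugation (AbC) method of Anosov and Katok \cite{AK}, in the real-analytic form developed in \cite{Ba,BK1,BK2}. Instead of circular systems we realize skew products whose powers converge to the elements of a prescribed abelian group action. The action can then be recovered from the diffeomorphism.

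In Section \ref{sec:codes} we attach to each binary linear code a factor of an infinite Cartesian power, and show that the factor remembers the code. Such powers and their factors are a classical source of examples \cite{Ru,JR}. Their analysis through the $\kappa$-weak mixing of Katok and Stepin \cite{Ka,St} goes back to del Junco and Lema\'nczyk \cite{JL}. We then choose the code at random, with probabilities given by the weights of a graph. By Kakutani's dichotomy for product measures \cite{Kak}, the resulting $\Z^2$-action remembers the weights up to a relabelling of the vertices and a small perturbation.

Section \ref{sec:cube} shows that this information is enough to encode closed subsets of $\UU$. The key is a Lipschitz map from a weighted Hamming cube to $\UU$ along which every isometry of $\UU$ lifts to a symmetry of the cube. Section \ref{sec:further} contains the remaining applications.

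\section{Preliminaries}

For a set $V$ we write $\Fin(V)$ for the collection of its finite subsets. Symmetric difference of sets is denoted by $+$. It makes $\Fin(V)$ a vector space over the field with two elements.

\subsection{Basics in ergodic theory}

All probability spaces are standard, and null sets are ignored. We write $\MPT(X)$ for the Polish group of invertible measure-preserving transformations of $X$ with the weak topology, and $d_c$ for a complete metric on it.

The contractions of $L^2(X)$ form a compact space in the weak operator topology. We fix a metric $d_w$ on this space and apply it to transformations through their Koopman operators $f\mapsto f\circ T$. It induces the weak topology on $\MPT(X)$. Weak limits of transformations are understood in this sense. The identity operator is $I$, and $\Theta$ is the orthogonal projection onto the constants.

An action of a countable abelian group is \emph{weakly mixing} if every common eigenfunction of its elements is constant. A transformation $T$ is \emph{rigid} if $T^{m_k}\to\id$ for some $m_k\to\infty$. We will use two standard facts. The first is immediate, and the second is the uniqueness of the ergodic decomposition.

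\begin{fact}\label{fact:eigen}
An eigenfunction of $T$ is an eigenfunction, with eigenvalue of modulus one, of every weak limit of powers of $T$.
\end{fact}

\begin{fact}\label{fact:decomp}
Suppose two actions of a countable group on a product $\Omega\times Y$ fix the first coordinate and are ergodic on almost every fiber. Then any isomorphism between them has the form $(u,y)\mapsto(\psi u,\Phi_uy)$. Here $\psi\in\MPT(\Omega)$, and for almost every $u$ the map $\Phi_u$ is an isomorphism between the actions on the fibers over $u$ and $\psi u$.
\end{fact}

\subsection{Real-analytic and smooth diffeomorphisms}\label{sec:diffeos}

Let $0<\rho<\infty$. A measure-preserving diffeomorphism $f$ of $\T^d$ belongs to $\Diff^\omega_\rho(\T^d,\mu)$ if $f$ and $f^{-1}$ have lifts of the form $\id+u$, where $u$ is $\Z^d$-periodic, extends holomorphically to the band $\{\max_i|\operatorname{Im}z_i|<\rho\}$, and extends continuously to its closure.\footnote{In \cite{BK2} the extension is only required to be bounded. We ask for continuity up to the boundary to ensure separability. Our space is a closed subspace of the one used there, so our reductions are also reductions into that space.} Uniform convergence of both lifts on the band, modulo integer translations, makes this a Polish space.

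The intersection $\Diff^\omega_\infty(\T^d,\mu)$ of these spaces is a group, and it is Polish for the topology of convergence on all bands. In setting $(\omega)$ we put $\mathcal D=\Diff^\omega_\infty(\T^d,\mu)$.

In setting $(\infty)$, the principal orbit theorem shows that the interior points with trivial stabilizer form an open set of full measure, which is a principal circle bundle over a connected manifold. Remove from the base the cut locus of a point for some complete metric. What remains is an open cell of full measure, over which the bundle is trivial. By the Moser theorem for non-compact manifolds \cite{GS}, two smooth positive probability densities on an open cell differ by a diffeomorphism. So an invariant open subset of full measure in the interior of $M$ is identified with $\T\times(0,1)^{d-1}$, in such a way that $\mu$ is Lebesgue measure and $R_t$ translates the first coordinate. In this setting $\mathcal D$ denotes the group of $\mu$-preserving diffeomorphisms with compact support in this subset.

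In both settings $M$ is now identified with $\T^d$ up to a null set, and the inclusion $\Diff(M)\to\MPT(M)$ is continuous. Moreover, for each $G\in\mathcal D$,
\begin{equation}\label{eq:cont}
t\longmapsto GR_tG^{-1}\quad\text{is continuous from $\T$ to }\Diff(M).
\end{equation}
In setting $(\omega)$ this holds because the lifts are entire and each closed band is compact modulo $\Z^d$. We fix a complete metric $d_M$ on $\Diff(M)$.

\subsection{The Urysohn space}

The space $\UU$ is complete and separable, and every isometric embedding into $\UU$ of a subset of a finite metric space extends to the whole finite space. In particular $\UU$ is geodesic. The following consequence is well known.

\begin{lemma}\label{lem:extend}
Every $1$-Lipschitz map into $\UU$ from a non-empty subset of a finite metric space extends to a $1$-Lipschitz map on the whole space.
\end{lemma}

\begin{proof}
We add one point at a time. Given $u_1,\dots,u_n\in\UU$ and positive numbers $r_i$ with $\dU(u_i,u_j)\le r_i+r_j$, we need $u$ with $\dU(u,u_i)\le r_i$ for all $i$. The numbers $r_i'=\min_j(r_j+\dU(u_j,u_i))\le r_i$ satisfy $|r_i'-r_j'|\le\dU(u_i,u_j)\le r_i'+r_j'$. They therefore define a one-point metric extension of $\{u_1,\dots,u_n\}$, and this extension is realized in $\UU$.
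\end{proof}

\section{Approximating measure-preserving transformations by diffeomorphisms}\label{sec:approx}

The following is a form of the approximation results of \cite{AK} in the smooth case and of \cite{Ba,BK1,BK2} in the real-analytic case. We include a proof of the version we need.

\begin{proposition}\label{prop:dense}
Let $q\ge1$. The group $\mathcal D_q$ of elements of $\mathcal D$ commuting with $R_{1/q}$ is dense in the centralizer of $R_{1/q}$ in $\MPT(M)$.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the closure of $\mathcal D_q$, which is a group. A \emph{shear in direction $i$} adds to $x_i$ a measurable function of the other coordinates. Every shear in direction $1$ lies in $\mathcal K$. Indeed, the function can be approximated in measure by real trigonometric polynomials in setting $(\omega)$, and by smooth compactly supported functions in setting $(\infty)$.

Put $\Xi=[0,1/q)\times[0,1)^{d-1}$. Each element of $\MPT(\Xi)$ extends uniquely to a transformation commuting with $R_{1/q}$. Call these extensions \emph{untwisted}. Any transformation commuting with $R_{1/q}$ is the product of an untwisted one and a map $x\mapsto R_{l(x)/q}x$, where $l:M\to\Z/q\Z$ is $R_{1/q}$-invariant. An untwisted transformation carries $l$ to a function of $x_2$ with the same distribution, and so conjugates the latter map to a shear in direction $1$. Hence it suffices to show that $\mathcal K$ contains the untwisted transformations.

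Divide $\T^d$ into cubes of side $1/(kq)$, with $k\ge2$. As $k$ varies, the permutations of the cubes of $\Xi$, acting by translations, are dense in $\MPT(\Xi)$. We show that their untwisted extensions lie in $\mathcal K$.

\emph{Setting $(\omega)$.} Trigonometric approximation shows that $\mathcal K$ also contains the shears in directions $i\neq1$ whose function is $1/q$-periodic in $x_1$. Fix a cube $c$ and $i\ne1$. Let $\sigma$ shift the line of cubes through $c$ in direction $1$ by one step, forward or backward. Let $\tau$ do the same to the line through $c$ in direction $i$ and to its translates under the powers of $R_{1/q}$. Both maps lie in $\mathcal K$. The commutator $\sigma\tau\sigma^{-1}\tau^{-1}$ is the product of the $q$ translates of a $3$-cycle on $\{c,\sigma c,\tau c\}$. The triples of this kind contained in $\Xi$ connect all cubes of $\Xi$, so these $3$-cycles generate all even permutations. Finally, every permutation becomes even when $k$ is doubled.

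\emph{Setting $(\infty)$.} It suffices to treat a transposition of two adjacent cubes. This is a product of three half-turns in a coordinate plane: one of the union of the two cubes and one of each cube. After rescaling, we must therefore approximate the map $(x_1,x_2,x')\mapsto(-x_1,-x_2,x')$ of $(-1,1)^d$ by compactly supported volume-preserving diffeomorphisms. Let $\phi_t$ be the Hamiltonian flow of $E=x_1^{2n}+x_2^{2n}$ on $\R^2\setminus\{0\}$, with time rescaled on each level curve so that the period is one. Then $\phi_{1/2}=-\id$. Let $\chi$ be a smooth compactly supported function on $(0,1)\times(-1,1)^{d-2}$ which equals $1/2$ on a large compact set. The diffeomorphism $x\mapsto(\phi_{\chi(E,x')}(x_1,x_2),x')$ preserves volume and has compact support. For large $n$ and suitable $\chi$ it equals the half-turn outside a set of arbitrarily small measure.
\end{proof}

\section{Real-analytic AbC method}\label{sec:abc}

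Throughout this section $\Gamma$ is a countable abelian group, $Y$ is a probability space (possibly a point), and $K$ is a compact zero-dimensional metrizable space. We are given measure-preserving actions $a_\kappa$ of $\Gamma$ on $Y$, for $\kappa\in K$, such that $\kappa\mapsto a_\kappa(\gamma)$ is continuous for each $\gamma$.

We put $X=\T^2\times Y$, write its points as $(\theta_1,\theta_2,y)$, and let $R_t$ translate $\theta_1$. Since $\T\times Y$ is non-atomic, we may identify $X$ with $M$ as a measure space with a circle action. Finally, $\iota$ denotes the involution $(\theta_1,\theta_2)\mapsto(\theta_1,\theta_2+\frac12)$ of $\T^2$.

\begin{theorem}\label{thm:abc}
There are $S\in\MPT(\T^2)$, transformations $T_\kappa\in\MPT(X)$, a number $\alpha\in\T$ and a continuous map $\kappa\mapsto f_\kappa\in\Diff(M)$ with the following properties.
\begin{enumerate}
\item $f_\kappa\cong T_\kappa$, and $f_\kappa$ has the same infinite jet as $R_\alpha$ along $\partial M$.
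\item The projection $X\to\T^2$ is a factor map from $T_\kappa$ to $S$. The transformation $S$ commutes with $\iota$, and $\frac12(I+\Theta)$ is a weak limit of powers of $S$.
\item If $\Phi\in\MPT(Y)$ conjugates $a_\kappa$ to $a_{\kappa'}$, then $\id\times\Phi$ conjugates $T_\kappa$ to $T_{\kappa'}$.
\item For each $\gamma\in\Gamma$ there are integers $m_k\to\infty$, independent of $\kappa$, with $T_\kappa^{m_k}\to\id\times a_\kappa(\gamma)$.
\end{enumerate}
\end{theorem}

\subsection{The conjugation maps}

Call a family $h=(h_\kappa)_{\kappa\in K}$ in $\MPT(X)$ \emph{natural} if
\[
h_\kappa(\theta,y)=\bigl(\bar h\theta,\ a_\kappa(c(\theta))y\bigr),
\]
where $\bar h\in\MPT(\T^2)$ commutes with $\iota$, the map $c:\T^2\to\Gamma$ is measurable with finite range, and neither depends on $\kappa$. Natural families form a group containing the rotations $R_t$. They are continuous in $\kappa$ and satisfy the analogue of property (3). Since $\Gamma$ is abelian, $h_\kappa$ commutes with every $\id\times a_\kappa(\gamma)$. We often suppress $\kappa$.

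\begin{lemma}\label{lem:step}
Let $H$ be a natural family, $q\ge1$, $\e>0$ and $\gamma\in\Gamma$. For each of the following two conditions there are a natural family $h$ commuting with $R_{1/q}$ and a number $t\in\T$ which satisfy it:
\begin{align}
\sup_{\kappa}\,d_w\bigl(HhR_th^{-1}H^{-1},\ \id\times a_\kappa(\gamma)\bigr)&<\e,\label{eq:taskgamma}\\
d_w\bigl(\bar H\bar hR_t\bar h^{-1}\bar H^{-1},\ \tfrac12(I+\Theta)\bigr)&<\e.\label{eq:taskstar}
\end{align}
\end{lemma}

\begin{proof}
Let $k$ be a large even integer.

For \eqref{eq:taskgamma}, let $l(\theta_1)\in\{0,\dots,k-1\}$ be the residue of $\lfloor kq\theta_1\rfloor$ modulo $k$. Put $h_\kappa(\theta,y)=(\theta,a_\kappa(\gamma)^{l(\theta_1)}y)$ and $t=1/(kq)$. Outside a set of measure $1/k$ we have $l(\theta_1+t)-l(\theta_1)=1$. Hence $HhR_th^{-1}H^{-1}$ agrees with $HR_tH^{-1}\circ(\id\times a_\kappa(\gamma))$ outside a set of measure $1/k$. As $k\to\infty$, the latter transformation tends to $\id\times a_\kappa(\gamma)$, uniformly in $\kappa$ because $K$ is compact.

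For \eqref{eq:taskstar}, let $\psi(\theta_1)=4kq\theta_1\bmod1$ if the fractional part of $kq\theta_1$ is less than $1/4$, and $\psi(\theta_1)=0$ otherwise. Put
\[
\tau(\theta)=(\theta_1,\theta_2+\psi(\theta_1)),\qquad\beta(\theta)=(\theta_1+k\theta_2,\theta_2),\qquad h=\beta\tau\times\id,\qquad t=\frac1{4kq}.
\]
Both $\tau$ and $\beta$ commute with $R_{1/q}$ and, as $k$ is even, with $\iota$. We have
\[
\tau R_t\tau^{-1}(\theta)=(\theta_1+t,\theta_2+\Delta(\theta_1)),\qquad\Delta(\theta_1)=\psi(\theta_1+t)-\psi(\theta_1).
\]
The function $\Delta$ has period $1/(kq)$. It vanishes on the two middle quarters of each period and is uniformly distributed in $\T$ on each of the other two. Thus $\int e^{2\pi in\Delta}=\frac12$ for every integer $n\ne0$.

The characters $e_m$, $m\in\Z^2$, satisfy $e_m\circ\beta=e_{(m_1,km_1+m_2)}$, and
\[
\langle e_m\circ\bar hR_t\bar h^{-1},e_{m'}\rangle=\langle e_m\circ\beta\circ\tau R_t\tau^{-1},e_{m'}\circ\beta\rangle.
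\]
Fix $m,m'$ and let $k$ be large. If $m\ne m'$, then $km_1+m_2\ne km_1'+m_2'$, and integration in $\theta_2$ gives zero. If $m=m'\neq0$, then $km_1+m_2\ne0$, and the value is $\frac12e^{2\pi im_1t}$. Therefore $\bar hR_t\bar h^{-1}\to\frac12(I+\Theta)$ as $k\to\infty$. This limit commutes with all Koopman operators, so conjugation by $\bar H$ does not change it.
\end{proof}

\subsection{The inductive construction}

\begin{proof}[Proof of Theorem \ref{thm:abc}]
Let $(\gamma_n)_{n\ge1}$ be a sequence in $\Gamma\sqcup\{*\}$ which takes every value infinitely often. We construct natural families $H_n$, locally constant maps $\kappa\mapsto G_n\in\mathcal D$, and rationals $\alpha_n$ and integers $m_n\ge n$ independent of $\kappa$. We write
\[
T_n=H_nR_{\alpha_n}H_n^{-1},\qquad f_n=G_nR_{\alpha_n}G_n^{-1},\qquad\Phi_n=G_nH_n^{-1}.
\]
Start with $H_0=G_0=\id$ and $\alpha_0=0$. At stage $n\ge1$ let $q$ be the denominator of $\alpha_{n-1}$, and make three choices.

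First apply Lemma \ref{lem:step} with $H=H_{n-1}$ and $\e=1/n$. Use \eqref{eq:taskgamma} with $\gamma=\gamma_n$ if $\gamma_n\in\Gamma$, and \eqref{eq:taskstar} if $\gamma_n=*$. This gives a family $h_n$ and a non-empty open set $O_n\subset\T$ of numbers $t$ satisfying the chosen inequality. Put $H_n=H_{n-1}h_n$.

Next choose a locally constant map $\kappa\mapsto g_n\in\mathcal D_q$ such that, with $G_n=G_{n-1}g_n$,
\begin{equation}\label{eq:Phi}
d_c(\Phi_n,\Phi_{n-1})<2^{-n}\qquad\text{for all }\kappa.
\end{equation}
To see that this is possible, note that $\Phi_n=G_{n-1}(g_nh_n^{-1})H_{n-1}^{-1}$. For a fixed $\kappa$, Proposition \ref{prop:dense} provides a suitable $g_n$. By continuity the same $g_n$ works on a neighborhood of $\kappa$. Now refine the resulting cover of $K$ by a finite clopen partition.

Finally, $h_n$ and $g_n$ commute with $R_{\alpha_{n-1}}$, so that $T_{n-1}=H_nR_{\alpha_{n-1}}H_n^{-1}$ and $f_{n-1}=G_nR_{\alpha_{n-1}}G_n^{-1}$. As $\kappa$ varies, $G_n$ takes finitely many values and $H_n$ ranges over a compact set. By \eqref{eq:cont}, every rational $\alpha_n\ne\alpha_{n-1}$ close enough to $\alpha_{n-1}$ therefore satisfies, for all $\kappa$,
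\begin{equation}\label{eq:close}
|\alpha_n-\alpha_{n-1}|<2^{-n},\quad d_M(f_n,f_{n-1})<2^{-n},\quad d_w(T_n^{m_j},T_{n-1}^{m_j})<2^{-n}\ \ (1\le j<n).
\end{equation}
Choose such an $\alpha_n$ with denominator so large that $m_n\alpha_n\in O_n$ for some $m_n\ge n$. This ends stage $n$.

By \eqref{eq:close}, $\alpha_n$ converges to some $\alpha$, and $f_n$ converges to some $f_\kappa\in\Diff(M)$ uniformly in $\kappa$. So $f_\kappa$ is continuous in $\kappa$. Since $f_n=R_{\alpha_n}$ near $\partial M$, the assertion about jets follows. By \eqref{eq:Phi}, $\Phi_n$ converges to some $\Phi_\kappa\in\MPT(X)$. Consequently $T_n=\Phi_n^{-1}f_n\Phi_n$ converges to $T_\kappa:=\Phi_\kappa^{-1}f_\kappa\Phi_\kappa$, and (1) holds.

Each $T_n$ is a natural family, so (3) passes to the limit. The Koopman operators of $T_n^{\pm1}$ converge strongly and preserve $L^2(\T^2)$. Hence $\bar T_n$ converges to a factor $S$ of $T_\kappa$, which is independent of $\kappa$ and commutes with $\iota$.

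By \eqref{eq:close} we have $d_w(T_\kappa^{m_n},T_n^{m_n})\le2^{-n}$. Moreover $T_n^{m_n}=H_nR_{m_n\alpha_n}H_n^{-1}$ with $m_n\alpha_n\in O_n$. Letting $n\to\infty$ along $\gamma_n=\gamma$ gives (4). Letting $n\to\infty$ along $\gamma_n=*$ and restricting to $L^2(\T^2)$ completes the proof of (2).
\end{proof}

\begin{corollary}\label{cor:abc}
Suppose all the actions $a_\kappa$ are weakly mixing. Then every $f_\kappa$ is weakly mixing and rigid, and $f_\kappa\cong f_{\kappa'}$ if and only if $a_\kappa\cong a_{\kappa'}$.
\end{corollary}

\begin{proof}
We may argue with $T_\kappa$. Rigidity is (4) with $\gamma=0$. By (4) and Fact \ref{fact:eigen}, an eigenfunction of $T_\kappa$ is a common eigenfunction of the action $\id\times a_\kappa$, so it depends only on $\theta$. By (2) it is then an eigenfunction of $\frac12(I+\Theta)$ with eigenvalue of modulus one, and hence constant.

If $a_\kappa\cong a_{\kappa'}$, then $T_\kappa\cong T_{\kappa'}$ by (3). Conversely, the sequences in (4) do not depend on $\kappa$. So an isomorphism from $T_\kappa$ to $T_{\kappa'}$ conjugates $\id\times a_\kappa$ to $\id\times a_{\kappa'}$, and Fact \ref{fact:decomp} gives $a_\kappa\cong a_{\kappa'}$.
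\end{proof}

\section{Systems defined by linear codes}\label{sec:codes}

Apply Theorem \ref{thm:abc} once with $Y$ and $K$ single points, and fix the resulting transformation $S$ of $Z=\T^2$. Let $S_0$ be its factor on $Z_0=Z/\iota$. Choose a measurable $\xi:Z\to\{\pm1\}$ with $\xi\circ\iota=-\xi$. The function $\varphi=\xi\cdot(\xi\circ S)$ is $\iota$-invariant, and we regard it as a function on $Z_0$.

\subsection{Factors of an infinite power}

Let $V$ be a countably infinite set, and let $S^V$ act coordinatewise on $Z^V$ with the product measure. Denote by $\mathcal A_v$ the $\sigma$-algebra generated by the image of $z_v$ in $Z_0$, and put $\mathcal A=\bigvee_v\mathcal A_v$. With $\xi_D(z)=\prod_{v\in D}\xi(z_v)$ we have the orthogonal decomposition
\begin{equation}\label{eq:walsh}
L^2(Z^V)=\bigoplus_{D\in\Fin(V)}\xi_D\,L^2(\mathcal A).
\end{equation}

\begin{definition}
A \emph{code} on $V$ is a linear subspace $C\subset\Fin(V)$ containing no singleton. We let $\mathcal B_C$ be the $\sigma$-algebra generated by $\mathcal A$ and the functions $\xi_D$, $D\in C$. It is $S^V$-invariant, and $S_C$ denotes the corresponding factor.
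\end{definition}

The space $L^2(\mathcal B_C)$ is the part of \eqref{eq:walsh} indexed by $C$. The zero code gives the factor $S_0^V$.

\begin{proposition}\label{prop:code}
Every $S_C$ is weakly mixing. If $\Phi$ is an isomorphism from $S_C$ to $S_{C'}$, then there is a unique permutation $\sigma$ of $V$ such that $\Phi$ carries $\mathcal A_v$ onto $\mathcal A_{\sigma v}$ for all $v$. It satisfies $\sigma C=C'$.
\end{proposition}

\begin{proof}
Let $\mathcal H_D$ be the space of functions which depend only on the coordinates in $D$ and have zero integral in each of them. Then $L^2(Z^V)=\bigoplus_{D\in\Fin(V)}\mathcal H_D$. We say that the functions in $\bigoplus_{|D|=n}\mathcal H_D$ have \emph{degree $n$}.

Take $m_k$ with $S^{m_k}\to\frac12(I+\Theta)$. Testing on elementary tensors shows that $(S^V)^{m_k}$ converges weakly to the operator $Q$ which multiplies functions of degree $n$ by $2^{-n}$. By Fact \ref{fact:eigen}, $S^V$ and its factors are weakly mixing. Moreover $Q$ preserves $L^2(\mathcal B_C)$ and $L^2(\mathcal B_{C'})$, and $\Phi$ intertwines its two restrictions. Hence $\Phi$ preserves the property of having degree $n$.

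\emph{Recovering the coordinates.} We claim that for $B\in\mathcal B_C$ the function $1_B-\int1_B$ has degree one if and only if $B\in\bigcup_v\mathcal A_v$. One direction is clear. For the other, write $1_B-\int1_B=\sum_vf_v(z_v)$ with real functions $f_v$ of mean zero. The sum of two independent non-constant random variables has at least three points in its support, so at most one $f_v$ is non-zero. Thus $B$ depends on a single coordinate $v$. As $\{v\}\notin C$, the component of $1_B$ in $\xi_{\{v\}}L^2(\mathcal A)$ vanishes, and $B\in\mathcal A_v$.

It follows that $\Phi$ maps $\bigcup_v\mathcal A_v$ onto itself. Two sets in this union, both of measure different from $0$ and $1$, belong to the same $\mathcal A_v$ exactly when their intersection lies in the union. This gives $\sigma$.

\emph{Recovering the code.} Let $D\in\Fin(V)$ have $n\ge1$ elements. We claim that $D\in C$ if and only if
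\begin{equation}\label{eq:test}
\begin{gathered}
\text{there is $0\neq f\in L^2(\mathcal B_C)$ such that $gf$ has degree $n$}\\
\text{for all $v\in D$ and all }g\in L^\infty(\mathcal A_v).
\end{gathered}
\end{equation}
Since $\Phi$ turns this condition for $(C,D)$ into the same condition for $(C',\sigma D)$, the claim finishes the proof.

If $D\in C$, then $f=\xi_D$ works. Conversely, assume \eqref{eq:test} and fix $v\in D$. Write $f=\sum_mf_m$, where $f_m$ has degree $m$ with respect to the coordinates other than $v$. Multiplication by $g\in L^\infty(\mathcal A_v)$ respects this decomposition. So for every such $g$, the function $gf_n$ does not depend on $z_v$, the function $gf_{n-1}$ has zero integral in $z_v$, and $gf_m=0$ for all other $m$. Taking first $g=1$ and then a non-constant $g$ shows that $f=f_{n-1}$. Hence $\int gf\,dz_v=0$ for all $g$, which means that $f$ changes sign when $\iota$ is applied to $z_v$.

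This holds for each $v\in D$, so $f\in\bigoplus_{D'\supset D}\mathcal H_{D'}$. As $f$ has degree $n$, it lies in $\mathcal H_D$. Being odd in each of its coordinates, it belongs to $\xi_DL^2(\mathcal A)$. Since $0\ne f\in L^2(\mathcal B_C)$, we conclude that $D\in C$.
\end{proof}

\subsection{Coding a countable family of graphs}

Let $W$ be a countably infinite set and let $J$ be the set of its two-element subsets. A graph on $W$ is a subset of $J$. Put
\[
P=\Z\times\Fin(J),\qquad E=P\times J,\qquad V=W\sqcup P\sqcup E.
\]
Given a family $\omega=(\omega_p)_{p\in P}$ of graphs on $W$, define for $e=(p,j)\in E$
\[
D_e=\begin{cases}\{e,p\}\cup j&\text{if }j\in\omega_p,\\ \{e,p\}&\text{if }j\notin\omega_p.\end{cases}
\]
Let $C(\omega)\subset\Fin(V)$ be the span of the sets $D_e$.

\begin{lemma}\label{lem:family}
$C(\omega)$ is a code. Suppose that $\omega_p\neq J$ and $\omega'_p\ne J$ for all $p$. If $\sigma$ is a permutation of $V$ with $\sigma W=W$ and $\sigma C(\omega)=C(\omega')$, then
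\[
\{\sigma\omega_p:p\in P\}=\{\omega'_p:p\in P\}.
\]
\end{lemma}

\begin{proof}
Define a linear map $\partial:\Fin(V)\to\Fin(W\sqcup P)$ by $\partial v=\{v\}$ for $v\in W\sqcup P$ and $\partial e=D_e\setminus\{e\}$ for $e\in E$. Its kernel is $C(\omega)$. No $\partial v$ is empty, so $C(\omega)$ is a code.

Two distinct elements of $V$ can have the same image under $\partial$ only if that image is $\{p\}$ for some $p\in P$. Since $\omega_p\neq J$, each $\{p\}$ is the image of at least two elements. Thus $v$ belongs to a two-element member of $C(\omega)$ if and only if $\partial v=\{p\}$ for some $p\in P$. For such $v$ put
\[
\Lk(v)=\bigl\{j\in J:\ j\cup\{v,v'\}\in C(\omega)\text{ for some }v'\notin W\cup\{v\}\bigr\}.
\]
The condition on $v'$ reads $\partial v'=\{p\}\cup j$, so $\Lk(v)=\omega_p$. This describes the set $\{\omega_p:p\in P\}$ in terms of $C(\omega)$ and $W$ alone, and the lemma follows.
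\end{proof}

The sets $D_e$ are linearly independent. Hence the signs $\xi_{D_e}$ are independent, uniformly distributed, and jointly independent of $\mathcal A$. So $S_{C(\omega)}$ is represented on the product space $Y_0=Z_0^V\times\{\pm1\}^E$, which does not depend on $\omega$, by
\begin{equation}\label{eq:Aomega}
A_\omega(z,\eta)=\Bigl((S_0z_v)_{v\in V},\ \bigl(\eta_e\textstyle\prod_{v\in D_e}\varphi(z_v)\bigr)_{e\in E}\Bigr).
\end{equation}

\subsection{From weighted graphs to actions of $\Z^2$}

A \emph{weighted graph} is a point of the compact space $\mathcal X=[0,\frac12]^J$. For $x,x'\in\mathcal X$ we write
\begin{align*}
x\approx_1x'&\quad\text{if}\quad\sum_{j\in J}|x(j)-x'(\sigma j)|<\infty\ \text{ for some permutation $\sigma$ of }W,\\
x\approx_2x'&\quad\text{if}\quad\sum_{j\in J}\Bigl(\sqrt{x(j)}-\sqrt{x'(\sigma j)}\Bigr)^2<\infty\ \text{ for some permutation $\sigma$ of }W.
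\end{align*}

Let $\Omega=[0,1]^{\Z\times J}$ with the product of Lebesgue measures. For $x\in\mathcal X$ and $u\in\Omega$ define a family $\omega^{x,u}$ of graphs by
\[
\omega^{x,u}_{(n,F)}=\{j\in J:u(n,j)<x(j)\}+F,\qquad(n,F)\in P.
\]
It consists of a sequence of independent random graphs with edge probabilities $x$, together with all their finite modifications. On $Y=\Omega\times Y_0$ put
\[
A_x(u,y)=(u,A_{\omega^{x,u}}\,y).
\]

Each coordinate of $Y$ other than the $z_v$, $v\in W$, carries an index $n\in\Z$. Grouping coordinates by this index writes $Y$ as $Z_0^W\times Y_1^\Z$. Let $B$ be the product of the identity of $Z_0^W$ and the shift of $Y_1^\Z$. The transformation $A_x$ acts on each copy of $Y_1$ by the same rule, which involves only that copy and $z|_W$. Hence $A_x$ commutes with $B$. We denote by $a_x$ the action of $\Z^2$ with generators $A_x$ and $B$.

\begin{proposition}\label{prop:action}
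The actions $a_x$ are weakly mixing and depend continuously on $x\in\mathcal X$. Moreover,
\[
x\approx_1x'\ \Longrightarrow\ a_x\cong a_{x'}\ \Longrightarrow\ x\approx_2x'.
\]
\end{proposition}

\begin{proof}
An eigenfunction of $B$ depends only on $z|_W$. On $Z_0^W$ the map $A_x$ acts as the weakly mixing transformation $S_0^W$. So $a_x$ is weakly mixing. By \eqref{eq:Aomega}, the $\eta_{(p,j)}$-coordinates of $A_x$ and $A_{x'}$ differ on a set of measure at most $|x(j)-x'(j)|$, and their $u$- and $z$-coordinates agree. This gives continuity.

\emph{The first implication.} A permutation of $W$ induces a relabelling of all coordinates of $Y$. This relabelling conjugates $a_x$ to the action attached to the relabelled weighted graph. We may therefore assume $\sum_j|x(j)-x'(j)|<\infty$. By the Borel--Cantelli lemma, for almost every $u$ all the sets
\[
F_n(u)=\omega^{x,u}_{(n,\emptyset)}+\omega^{x',u}_{(n,\emptyset)},\qquad n\in\Z,
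\]
are finite. The permutation $\pi_u(n,F)=(n,F+F_n(u))$ of $P$ satisfies $\omega^{x',u}_{\pi_up}=\omega^{x,u}_p$. Extend it to $V$ by the identity on $W$ and by $(p,j)\mapsto(\pi_up,j)$ on $E$. Permuting the coordinates of the fiber over $u$ by $\pi_u$ defines an element of $\MPT(Y)$ which conjugates $A_x$ to $A_{x'}$. It acts on each copy of $Y_1$ separately and by the same rule, so it commutes with $B$.

\emph{The second implication.} Let $\Phi$ conjugate $a_x$ to $a_{x'}$. The $B$-invariant sets are those depending only on $z|_W$. Hence $\Phi$ projects to an automorphism $\Phi_W$ of $S_0^W$. Let $\sigma$ be the permutation of $W$ which Proposition \ref{prop:code}, applied to the zero code on $W$, associates with $\Phi_W$.

Fact \ref{fact:decomp}, applied to $A_x$ and $A_{x'}$, shows that $\Phi(u,y)=(\psi u,\Phi_uy)$. Here, for almost every $u$, the map $\Phi_u$ is an isomorphism from $S_{C(\omega^{x,u})}$ to $S_{C(\omega^{x',\psi u})}$. By Fubini's theorem $\Phi_u$ projects to $\Phi_W$ for almost every $u$. So the permutation of $V$ associated with $\Phi_u$ extends $\sigma$, which does not depend on $u$.

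Since $x,x'\le\frac12$, almost surely none of our graphs equals $J$. Proposition \ref{prop:code} and Lemma \ref{lem:family} now give, for almost every $u$,
\begin{equation}\label{eq:match}
\sigma\omega^{x,u}_{(0,\emptyset)}+\omega^{x',\psi u}_{(n,\emptyset)}\ \text{ is finite for some }n\in\Z.
\end{equation}
The first graph in \eqref{eq:match} has the product law $\nu$ with edge probabilities $x(\sigma^{-1}j)$. As $\psi$ preserves measure, for each fixed $n$ the second has the product law $\nu'$ with edge probabilities $x'(j)$.

Suppose that the sum defining $\approx_2$ diverges for $\sigma$. We follow Kakutani \cite{Kak}. Since
\[
\sqrt{ab}+\sqrt{(1-a)(1-b)}\le1-\tfrac12(\sqrt a-\sqrt b)^2\qquad(0\le a,b\le1),
\]
there are disjoint finite sets $J_k\subset J$ on which the marginals $\nu_k,\nu_k'$ satisfy $\sum_{G\subset J_k}\sqrt{\nu_k(G)\nu_k'(G)}\le2^{-k}$. For $\mathcal T_k=\{G\subset J_k:\nu_k(G)\ge\nu_k'(G)\}$ it follows that $\nu_k(\mathcal T_k^c)+\nu_k'(\mathcal T_k)\le2^{-k}$. The set
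\[
\mathcal T=\{G\subset J:G\cap J_k\in\mathcal T_k\text{ for all large }k\}
\]
is invariant under finite modifications, and $\nu(\mathcal T)=1$, $\nu'(\mathcal T)=0$. This contradicts \eqref{eq:match}. Hence $x\approx_2x'$.
\end{proof}

\section{Representation of closed sets by weighted graphs}\label{sec:cube}

\subsection{Lifting isometries to a weighted cube}

We call the numbers $\delta_k=4^{-k-2}$, $k\ge0$, \emph{weights}. Fix a sequence $(w_i)_{i\in\N}$ of weights in which every weight occurs infinitely often. For $s\subset\N$ put $\|s\|=\sum_{i\in s}w_i$, and let
\[
\Cube=\{s\subset\N:\|s\|<\infty\}
\]
with the metric $\|s+s'\|$. This is a complete metric space without isolated points, and $\Cube_0=\Fin(\N)$ is dense in it.

\begin{definition}
A $1$-Lipschitz map $\Psi:\Cube\to\UU$ is \emph{rich} if the following holds. Let $A\subset\Cube_0$ be finite, let $\delta$ be a weight, and let $g:A\to\UU$ be $1$-Lipschitz with $\dU(g(s),\Psi(s))\le\delta$ on $A$. Then for every $\e>0$ there are infinitely many $i$ with $w_i=\delta$ such that
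\[
\dU\bigl(\Psi(s+\{i\}),g(s)\bigr)<\e\qquad\text{for all }s\in A.
\]
\end{definition}

\begin{lemma}\label{lem:rich}
Rich maps exist. If $\Psi$ is rich, then $\Psi(\Cube_0)$ is dense in $\UU$.
\end{lemma}

\begin{proof}
We define $\Psi$ on the subsets of $\{0,\dots,n-1\}$ by induction on $n$, starting with any value of $\Psi(\emptyset)$. As soon as $\Psi$ is defined on a finite set $A$, choose for each weight $\delta$ a countable dense set of maps $g$ as in the definition. This produces countably many tasks $(A,\delta,g)$ in all. Assign to each task infinitely many later stages $n$ with $w_n=\delta$, with at most one task per stage.

If stage $n$ has the task $(A,\delta,g)$, set $\Psi(s+\{n\})=g(s)$ for $s\in A$. The map remains $1$-Lipschitz, because for $s\in A$ and $s'\subset\{0,\dots,n-1\}$ we have
\[
\dU(g(s),\Psi(s'))\le\delta+\|s+s'\|=\|s+\{n\}+s'\|.
\]
Whether or not there was a task, extend $\Psi$ to all subsets of $\{0,\dots,n\}$ by Lemma \ref{lem:extend}. The resulting map on $\Cube_0$ extends by continuity to a rich map on $\Cube$.

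Applying richness to singletons $A$ shows that the closure of $\Psi(\Cube_0)$ contains the open $\delta_0$-ball about each of its points. As $\UU$ is connected, this closure is $\UU$.
\end{proof}

The next proposition says that a rich map is unique up to a symmetry of the cube. Its proof is an approximate back-and-forth argument of the kind used for the Gurarii space in \cite{KS}. Here each error is absorbed by translating along a new coordinate of comparable weight.

\begin{proposition}\label{prop:lift}
Let $\Psi$ and $\Psi'$ be rich. Then there are $b\in\Cube$ and a weight-preserving permutation $\pi$ of $\N$ such that $\Psi(s)=\Psi'(b+\pi s)$ for all $s\in\Cube$.
\end{proposition}

\begin{proof}
A \emph{match} is a triple $(F,\pi,b)$, where $F\subset\N$ is finite, $\pi:F\to\N$ is injective and weight-preserving, and $b\in\Cube_0$. Its \emph{error} is
\[
\max_{s\subset F}\dU\bigl(\Psi(s),\Psi'(b+\pi s)\bigr).
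\]
We use two operations on matches.

\emph{Correction. If the error is at most a weight $\delta$, it can be made arbitrarily small by replacing $b$ with $b+\{i\}$ for some $i$ of weight $\delta$.} Indeed, apply richness of $\Psi'$ to $A=\{b+\pi s:s\subset F\}$ and $g(b+\pi s)=\Psi(s)$.

\emph{Extension. If the error is at most $\e>0$, any given index can be added to the domain, or to the range, of $\pi$, with the same $b$ and with error at most $2\e$.} Let $i\notin F$. Give the set of pairs $(s,c)$, with $s\subset F\cup\{i\}$ and $c\in\{0,1\}$, the metric $\|s+s'\|+\e|c-c'|$. The partial map
\[
G(s,0)=\Psi(s)\quad(s\subset F\cup\{i\}),\qquad G(s,1)=\Psi'(b+\pi s)\quad(s\subset F)
\]
is $1$-Lipschitz. Extend it to all pairs by Lemma \ref{lem:extend}, and put $g(b+\pi s)=G(s+\{i\},1)$ for $s\subset F$. Then $g$ is $1$-Lipschitz on $A$, and $g(b+\pi s)$ lies within $w_i$ of $\Psi'(b+\pi s)$ and within $\e$ of $\Psi(s+\{i\})$. Richness gives $i'\notin\pi F$ of weight $w_i$ such that $\Psi'(b+\pi s+\{i'\})$ lies within $\e$ of $g(b+\pi s)$ for all $s\subset F$. Setting $\pi i=i'$ extends the domain as required. To extend the range, exchange the roles of the two rich maps $\Psi$ and $\Psi'(b+\cdot)$, and replace $\pi$ by $\pi^{-1}$.

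Since $\Psi'(\Cube_0)$ is dense, there is a match with $F=\emptyset$ and error at most $\delta_0$. Given a match $(F_n,\pi_n,b_n)$ with error at most $\delta_n$, correct it so that the error is at most $\delta_{n+1}/4$. Then extend it at most twice, so that $n$ lies in both the domain and the range. The new match has error at most $\delta_{n+1}$, and $\|b_{n+1}+b_n\|=\delta_n$.

Thus $b_n$ converges to some $b\in\Cube$, and $\pi=\bigcup_n\pi_n$ is a weight-preserving permutation of $\N$. Passing to the limit gives $\Psi(s)=\Psi'(b+\pi s)$ for $s\in\Cube_0$, and then for all $s$ by continuity.
\end{proof}

From now on we fix a rich map $\Psi$. For $g\in\Iso(\UU)$ the map $g\circ\Psi$ is also rich, so we obtain the following.

\begin{corollary}\label{cor:lift}
For each $g\in\Iso(\UU)$ there is an isometry of $\Cube$ of the form $\Sigma s=b+\pi s$, with $b\in\Cube$ and $\pi$ a weight-preserving permutation, such that $\Psi\circ\Sigma=g\circ\Psi$.
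\end{corollary}

\subsection{The weighted graph of a closed set}

We now specify the vertex set $W=W_0\sqcup L$ by
\[
W_0=\Cube_0\times\Cube_0,\qquad L=L_1\sqcup L_2\sqcup\{*\},\qquad L_m=\{m\}\times\N\times\{0,1\}.
\]
For $\Lambda\in\Cl(\UU)$ and $r=(s_1,s_2)\in\Cube^2$ put
\[
\chi_\Lambda(r)=\dU(\Psi s_1,\Psi s_2)+\dU(\Psi s_1,\Lambda),
\]
and define a vector $v_\Lambda(r,\cdot)\in[0,\frac12]^L$ by
\[
v_\Lambda\bigl(r,(m,i,c)\bigr)=\begin{cases}mw_i&\text{if }1_{s_m}(i)=c,\\0&\text{otherwise,}\end{cases}
\qquad v_\Lambda(r,*)=\frac14+\frac1{4(1+\chi_\Lambda(r))}.
\]
The coordinates in $L_m$ record exactly the point $s_m$, and the coordinate $*$ records $\chi_\Lambda(r)$. For $r'=(s_1',s_2')$ we have, with both sums taken over $l\in L_1\cup L_2$,
\begin{equation}\label{eq:norms}
\sum_l|v_\Lambda(r,l)-v_\Lambda(r',l)|=\sum_l\Bigl(\sqrt{v_\Lambda(r,l)}-\sqrt{v_\Lambda(r',l)}\Bigr)^2=2\|s_1+s_1'\|+4\|s_2+s_2'\|.
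\end{equation}
In particular $r\mapsto v_\Lambda(r,\cdot)$ is continuous for the $\ell^1$-distance.

Define $x_\Lambda\in\mathcal X$ by $x_\Lambda(\{r,l\})=v_\Lambda(r,l)$ for $r\in W_0$ and $l\in L$, and by $x_\Lambda=0$ on all other pairs. The map $\Lambda\mapsto x_\Lambda$ is Borel.

\begin{proposition}\label{prop:graph}
If $\Lambda'=g\Lambda$ for some $g\in\Iso(\UU)$, then $x_\Lambda\approx_1x_{\Lambda'}$. If $x_\Lambda\approx_2x_{\Lambda'}$, then $\Lambda'=g\Lambda$ for some $g\in\Iso(\UU)$.
\end{proposition}

\begin{proof}
Let $\Lambda'=g\Lambda$. Take $\Sigma s=b+\pi s$ from Corollary \ref{cor:lift} and let it act diagonally on $\Cube^2$. Then $\chi_{\Lambda'}\circ\Sigma=\chi_\Lambda$. Define a permutation $\sigma$ of $L$ by $\sigma(*)=*$ and
\[
\sigma(m,i,c)=\bigl(m,\ \pi i,\ c+1_b(\pi i)\bmod2\bigr).
\]
It satisfies $v_{\Lambda'}(\Sigma r,\sigma l)=v_\Lambda(r,l)$ for all $r$ and $l$.

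It remains to define $\sigma$ on $W_0$. We match two dense sequences, as in the Weyl--von Neumann theorem or in \cite{Zi}. Both $W_0$ and $\Sigma W_0$ have infinitely many points in every non-empty open subset of $\Cube^2$. At step $n$, working alternately from the two sides, match the first unmatched point to an unmatched point on the other side so that their vectors $v_{\Lambda'}$ are within $2^{-n}$ in $\ell^1$. This yields a permutation $\sigma$ of $W_0$ with
\[
\sum_{j\in J}|x_\Lambda(j)-x_{\Lambda'}(\sigma j)|=\sum_{r\in W_0}\sum_{l\in L}|v_{\Lambda'}(\Sigma r,l)-v_{\Lambda'}(\sigma r,l)|<\infty.
\]

Conversely, let $\sigma$ witness $x_\Lambda\approx_2x_{\Lambda'}$. The \emph{cluster set} of a vertex is the set of limits of the edge values along sequences of distinct edges at that vertex. Since $x_\Lambda(j)-x_{\Lambda'}(\sigma j)\to0$ as $j$ leaves finite sets, $\sigma$ preserves cluster sets. For any closed set, the cluster set of a vertex in $W_0$ is an infinite subset of $[0,\frac18]$, that of $(m,i,c)$ is $\{0,mw_i\}$, and that of $*$ meets $[\frac14,\frac12]$. No weight is twice another. So $\sigma$ preserves each of $W_0$, $L_1$, $L_2$ and $\{*\}$.

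Given $r\in\Cube^2$, choose distinct $r_n\in W_0$ converging to $r$. Then
\[
\sum_{l\in L}\Bigl(\sqrt{v_\Lambda(r_n,l)}-\sqrt{v_{\Lambda'}(\sigma r_n,\sigma l)}\Bigr)^2\longrightarrow0.
\]
By \eqref{eq:norms} and the triangle inequality in $\ell^2$, the sequence $\sigma r_n$ is Cauchy in $\Cube^2$. Its limit $r'$ satisfies $v_{\Lambda'}(r',\sigma l)=v_\Lambda(r,l)$ for all $l\in L$. The equations for $l\in L_m$ determine the $m$-th component of $r'$ from the $m$-th component of $r$. Thus $r'=(\Sigma_1s_1,\Sigma_2s_2)$ for two maps $\Sigma_1,\Sigma_2:\Cube\to\Cube$. They are bijections, since the same argument for $\sigma^{-1}$ produces their inverses. The equation for $l=*$ says that
\[
\dU(\Psi\Sigma_1s_1,\Psi\Sigma_2s_2)+\dU(\Psi\Sigma_1s_1,\Lambda')=\dU(\Psi s_1,\Psi s_2)+\dU(\Psi s_1,\Lambda).
\]
Minimizing over $s_2$, and then subtracting, we get
\[
\dU(\Psi\Sigma_1s_1,\Lambda')=\dU(\Psi s_1,\Lambda),\qquad\dU(\Psi\Sigma_1s_1,\Psi\Sigma_2s_2)=\dU(\Psi s_1,\Psi s_2).
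\]
The second identity with $s_1=s_2$ gives $\Psi\Sigma_1=\Psi\Sigma_2$. It then shows that $\Psi s\mapsto\Psi\Sigma_1s$ is a well-defined isometry of the dense set $\Psi(\Cube)$ onto itself. Let $g\in\Iso(\UU)$ be its extension. By the first identity, $\dU(gu,\Lambda')=\dU(u,\Lambda)$ for all $u\in\UU$. Hence $g\Lambda=\Lambda'$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K=(\{0,1\}^\N)^J$. Binary expansion in each coordinate gives a continuous surjection $\kappa\mapsto x(\kappa)$ from $K$ onto $\mathcal X$, with a Borel right inverse $x\mapsto\kappa(x)$. By Proposition \ref{prop:action} we may apply Theorem \ref{thm:abc} and Corollary \ref{cor:abc} to $\Gamma=\Z^2$ and the actions $a_{x(\kappa)}$. Put
\[
\mathsf F(\Lambda)=f_{\kappa(x_\Lambda)}.
\]
This map is Borel and has properties (1) and (3). By Corollary \ref{cor:abc}, $\mathsf F(\Lambda)\cong\mathsf F(\Lambda')$ if and only if $a_{x_\Lambda}\cong a_{x_{\Lambda'}}$. Propositions \ref{prop:action} and \ref{prop:graph} give the cycle of implications
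\[
\Lambda'\in\Iso(\UU)\Lambda\ \Longrightarrow\ x_\Lambda\approx_1x_{\Lambda'}\ \Longrightarrow\ a_{x_\Lambda}\cong a_{x_{\Lambda'}}\ \Longrightarrow\ x_\Lambda\approx_2x_{\Lambda'}\ \Longrightarrow\ \Lambda'\in\Iso(\UU)\Lambda,
\]
which proves (2).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:analytic} and \ref{thm:abstract}]
The inclusions
\[
\Diff^\omega_\infty(\T^d,\mu)\subset\Diff^\omega_\rho(\T^d,\mu)\subset\MPT(\T^d)
\]
are continuous. Ergodicity, weak mixing and zero entropy are Borel conditions on $\MPT(\T^d)$. By Fact \ref{fact:GK} and Theorem \ref{thm:main} in setting $(\omega)$, every orbit equivalence relation is Borel reducible to each of the relations in question. Each of them is reduced by inclusion to the orbit relation of the conjugation action of $\MPT(\T^d)$ on itself.
\end{proof}

\section{Further applications}\label{sec:further}

\subsection{Smooth diffeomorphisms of an arbitrary manifold}

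\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The upper bound again comes from the inclusion in $\MPT(M)$. A non-trivial circle action becomes effective after dividing by its finite kernel. So the second assertion follows from Fact \ref{fact:GK} and Theorem \ref{thm:main} in setting $(\infty)$.

For general $M$, choose a chart in the interior of $M$ whose image contains $\{x\in\R^d:|x|\le2\}$ and in which $\mu$ is a constant multiple of Lebesgue measure. Apply Theorem \ref{thm:main} to the closed unit ball, with $R_t$ rotating the first two coordinates. Choose a smooth function $\chi:[0,2]\to\T$ equal to $\alpha$ on $[0,1]$ and to $0$ near $2$. Extend each $\mathsf F(\Lambda)$ by $x\mapsto R_{\chi(|x|)}x$ on $\{1\le|x|\le2\}$, and by the identity on the rest of $M$. By property (3) the extension lies in $\Diff^\infty(M,\mu)$, and it depends on $\Lambda$ in a Borel way.

Outside the unit ball the extension does not depend on $\Lambda$ and has no ergodic component of positive measure. Hence the unit ball is the only atom of the $\sigma$-algebra of invariant sets, and every isomorphism between two extensions preserves it. So two extensions are isomorphic if and only if $\mathsf F(\Lambda)\cong\mathsf F(\Lambda')$.
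\end{proof}

\subsection{Polish groups as quotients of unitary groups}

\begin{proof}[Proof of Theorem \ref{thm:unitary}]
The kernel $e^{-\|s+s'\|}=\prod_ie^{-w_i|1_s(i)-1_{s'}(i)|}$ on $\Cube$ is positive definite, because each factor is. So there is a separable Hilbert space $\mathcal H$, spanned by unit vectors $e_s$, $s\in\Cube$, with $\langle e_s,e_{s'}\rangle=e^{-\|s+s'\|}$. The map $s\mapsto e_s$ is a topological embedding. Each $\Sigma\in\Iso(\Cube)$ induces the unitary operator $e_s\mapsto e_{\Sigma s}$. This embeds the Polish group $\Iso(\Cube)$, with the topology of pointwise convergence, as a topological subgroup of the unitary group of $\mathcal H$. A Polish subgroup is closed.

Let $\widetilde G$ be the closed subgroup of those $\Sigma\in\Iso(\Cube)$ which preserve the pseudometric $\dU(\Psi s,\Psi s')$. Since $\Psi(\Cube)$ is dense, each $\Sigma\in\widetilde G$ determines a unique $g\in\Iso(\UU)$ with $\Psi\Sigma=g\Psi$, and $\Sigma\mapsto g$ is a continuous homomorphism. It is onto by Corollary \ref{cor:lift}.

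By Uspenskij's theorem \cite{Us}, every Polish group $G$ is isomorphic to a closed subgroup of $\Iso(\UU)$. The preimage of this subgroup in $\widetilde G$ is closed and maps continuously onto $G$. By the open mapping theorem for Polish groups, this map is a quotient map.
\end{proof}

Every orbit relation of a quotient of a closed subgroup of a Polish group is Borel reducible to an orbit relation of that group, by the Mackey--Hjorth theorem \cite[Theorem 3.5.2]{Gao}. Hence the unitary group induces a complete orbit equivalence relation, which answers \cite[Question 9.3]{Sa}. Ding, Li and Peng \cite{DLP} had earlier found a different non-universal Polish group with this property.

\end{document}
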